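\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{intheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dpt}{dp}
\DeclareMathOperator{\Refl}{Refl}
\DeclareMathOperator{\Aut}{Aut}

\title{The two-level principle for coherent sheaves on moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

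\begin{document}

\begin{abstract}
We extend Grothendieck's two-level principle for the moduli stack of stable curves to coherent sheaves and ramified covers. A formal section of a vector bundle along the one-dimensional boundary strata is algebraic. A reflexive analytic sheaf near the two-dimensional strata extends to an algebraic sheaf on the whole stack. We deduce the two-level principle for the \'etale fundamental group of every dense open substack.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The stack $\Mbar_{g,n}$ of stable complex curves is stratified by dual graphs. Write $Z_k$ for the union of the strata of dimension at most $k$. Thus $Z_0$ is the finite set of curves glued from three-pointed lines, and $Z_1$ is glued from copies of $\Mbar_{0,4}$ and $\Mbar_{1,1}$. The spaces $\Mbar_{0,5}$ and $\Mbar_{1,2}$ first appear in $Z_2$.

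In the \emph{Esquisse d'un programme} \cite{Gro}, Grothendieck proposed that the tower of Teichm\"uller groupoids is controlled by these first two levels, the first giving generators and the second giving relations. He expressed this as a statement about fundamental groups at infinity; see \cite{Loc}. It has been proved by means of pants decompositions of surfaces \cite{HT,HLS,BK}. The same principle appears in conformal field theory, where crossing symmetry in genus $0$ and modularity in genus $1$ should suffice to produce amplitudes in every genus \cite{FS,Son,MS}.

The topological theorem concerns locally constant objects on $\M_{g,n}$. It does not say whether compatible power series along $Z_1$ converge, or whether a holomorphic vector bundle near $Z_2$ extends. Nor does it apply to covers which ramify inside $\M_{g,n}$. Such questions are usually answered by Lefschetz theorems for ample divisors. For $g\ge3$, however, $\M_g$ contains complete curves, so its boundary supports no ample divisor. We answer all three questions for every $g$ and $n$.

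\subsection{Formal sections along the first level}
Let $I_k$ be the ideal of $Z_k$. For a vector bundle $E$ on $\Mbar_{g,n}$ put
\[
H^i(\widehat Z_k,E)=\varprojlim_m H^i(\Mbar_{g,n},E/I_k^mE).
\]

\begin{intheorem}\label{thm:formal}
Let $k\in\{1,2\}$. For every vector bundle $E$ on $\Mbar_{g,n}$, the map
\[
H^i(\Mbar_{g,n},E)\to H^i(\widehat Z_k,E)
\]
is bijective for $i<k$ and injective for $i=k$. In particular, every formal section of $E$ along $Z_1$ is the expansion of a unique algebraic section.
\end{intheorem}

For example, let $E$ be a power of the Hodge line bundle. A formal section along $Z_1$ gives, for each trivalent graph, a power series in the smoothing parameters of the nodes. These series are tied together one edge at a time, over $\Mbar_{0,4}$ or $\Mbar_{1,1}$. The theorem says that they converge and define a single Teichm\"uller modular form. No bound on their coefficients is assumed. The same holds for formal rational functions (Corollary~\ref{cor:G3}).

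\subsection{Sheaves and covers near the second level}
For a compact subset $K\subset\Mbar_{g,n}$, let $\Refl(K)$ be the category of germs along $K$ of reflexive coherent analytic sheaves.

\begin{intheorem}\label{thm:sheaves}
Restriction from algebraic reflexive coherent sheaves on $\Mbar_{g,n}$ to $\Refl(Z_k)$ is fully faithful for $k=1$, and is an equivalence for $k=2$.
\end{intheorem}

Applying this to sheaves of algebras gives a birational form of Grothendieck's principle.

\begin{intheorem}\label{thm:covers}
Let $U\subset\Mbar_{g,n}$ be any dense Zariski open substack. Consider the restriction functor
\[
\{\text{finite \'etale covers of }U\}\to
\varinjlim_{W\supset Z_k}\{\text{finite covering spaces of }U\cap W\},
\]
where $W$ runs over the classical open neighbourhoods of $Z_k$. It is fully faithful for $k=1$, and is an equivalence for $k=2$.
\end{intheorem}

For $U=\M_{g,n}$ this is the profinite form of the classical theorem. To our knowledge it was not known for general $U$. It implies that the monodromy group of any finite enumerative problem on a general curve is generated by loops in an arbitrarily small connected neighbourhood of $Z_1$.

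We work in characteristic $0$ throughout. In Theorem~\ref{thm:sheaves} the sheaf must be given on an actual neighbourhood of $Z_2$; we do not prove that formal vector bundles along $Z_2$ are algebraic.

\subsection{Comparison to formal Fourier--Jacobi series}
Bruinier and Westerholt-Raum \cite{BR} prove that symmetric formal Fourier--Jacobi series are Siegel modular forms. Theorem~\ref{thm:formal} is an analogue for curves. Their proof uses dimension estimates for Jacobi forms. Ours passes to genus $0$ through Hurwitz spaces of small degree.

\subsection{Comparison to bounds on cohomological dimension}
The use of Hurwitz spaces to prove vanishing theorems on $\M_g$ goes back to Diaz \cite{Dia} and Looijenga \cite{Loo}. Looijenga conjectured that $\M_g$ is covered by $g-1$ affines, and Mondello \cite{Mon} bounded its Dolbeault cohomological dimension by $2g-2$. Theorem~\ref{thm:formal} needs a bound for algebraic cohomology, but a weak one is enough (Proposition~\ref{prop:Mh}). Theorem~\ref{thm:sheaves} uses Mondello's exhaustion functions, together with the extension theorems of Andreotti--Grauert and Siu--Trautmann.

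\section{Conventions}

We work over $\mathbb C$. Fix $g,n$ with $2g-2+n>0$, and write $X=\Mbar_{g,n}$ and $N=3g-3+n$. Algebraic stacks are separated Deligne--Mumford stacks with quasi-projective coarse space. We write $M_h\subset\overline M_h$ for the coarse spaces of $\M_h\subset\Mbar_h$. We identify algebraic and analytic coherent sheaves on $X$ by GAGA \cite{PY}.

\subsection{Strata}\label{sec:strata}
Let $S_\Gamma\subset X$ be the smooth locally closed substack of curves with dual graph $\Gamma$. Gluing identifies it with the quotient of $\M_\Gamma=\prod_v\M_{g_v,n_v}$ by $\Aut(\Gamma)$. Let $\mathcal C_h^m$ be the $m$-fold fibre power of the universal curve over $\M_h$, and consider
\begin{equation}\label{eq:partial}
q\colon \M_\Gamma^+=\prod_{g_v\ge2}\mathcal C_{g_v}^{n_v}\times\prod_{g_v\le1}\Mbar_{g_v,n_v}
\longrightarrow B_\Gamma=\prod_{g_v\ge2}\M_{g_v}.
\end{equation}
The map $q$ is smooth and proper, and $\M_\Gamma$ is the complement of an effective Cartier divisor in $\M_\Gamma^+$.

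We use the standard fact that the following smooth stacks have affine coarse spaces, where $\mathcal H_3$ is the hyperelliptic locus:
\begin{equation}\label{eq:affine}
\M_{0,m},\qquad \M_{1,m},\qquad \M_2,\qquad \mathcal H_3,\qquad \M_3\setminus\mathcal H_3.
\end{equation}
The last three have dimensions $3$, $5$ and $6$.

\subsection{Cohomological dimension}\label{sec:cd}
Let $\cd(S)$ be the largest $i$ such that $H^i(S,F)\ne0$ for some quasi-coherent sheaf $F$. It is the same for a stack and its coarse space. We use the following standard properties; see \cite{Har68,Har70}.
\begin{enumerate}
\item If $S'\to S$ is affine then $\cd(S')\le\cd(S)$, with equality if the map is finite and surjective.
\item If $S'\to S$ is proper with fibres of dimension at most $r$, then $\cd(S')\le\cd(S)+r$.
\item On a quasi-projective variety it suffices to test vector bundles $F$.
\end{enumerate}
For $S$ of pure dimension we put $\dpt(S)=\dim S-\cd(S)$.

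\subsection{Germs of sheaves}
Let $K$ be a compact subset of a complex orbifold $Y$. We define $\Refl(K)$ as the direct limit, over open neighbourhoods of $K$, of the categories of reflexive coherent sheaves. Equivalently, its objects are the $\cO_Y|_K$-modules which are locally restrictions of reflexive coherent sheaves. If $\cF$ and $\cG$ are reflexive then so is $\mathcal Hom(\cF,\cG)$. Hence a restriction functor is fully faithful as soon as it is bijective on sections of reflexive sheaves.

\section{Cohomological dimension of strata}

\subsection{Adding a stratum}

\begin{lemma}\label{lem:strata}
Let $U$ be a smooth stack of pure dimension, with a finite filtration by closed substacks. Suppose that each successive difference $S$ is smooth of pure dimension and has $\dpt(S)\ge m$. Then $\dpt(U)\ge m$.
\end{lemma}
\begin{proof}
Let $S$ be the smallest nonempty member of the filtration, and let $c$ be its codimension. For quasi-coherent $F$ there is an exact sequence
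\[
H^i_S(U,F)\to H^i(U,F)\to H^i(U\setminus S,F).
\]
Since $S$ is locally cut out by $c$ equations, the local cohomology sheaves $\mathcal H^j_S(F)$ vanish for $j>c$. Each of them is an increasing union of finite extensions of quasi-coherent $\cO_S$-modules. Hence $H^i_S(U,F)=0$ for $i>c+\cd(S)$, and $c+\cd(S)\le\dim U-m$. We conclude by induction on the length of the filtration.
\end{proof}

\begin{corollary}\label{cor:genus0}
For $b\ge6$, let $V_b\subset\Mbar_{0,b}$ be the union of the strata of dimension at least $3$. Then $\cd(V_b)\le b-6$.
\end{corollary}
\begin{proof}
The set $V_b$ is open of dimension $b-3$, and its strata are affine.
\end{proof}

\subsection{Passing to genus zero}

\begin{lemma}\label{lem:six}
Let $C$ be a smooth curve of genus $h\ge4$. A nonconstant map $C\to\mathbb P^1$ of degree $e\le(h+3)/2$ has at least six branch points.
\end{lemma}
\begin{proof}
With at most five, Riemann--Hurwitz gives $2h-2+2e\le5(e-1)$. Then $2h+3\le3e\le3(h+3)/2$, so $h\le3$.
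\end{proof}

\begin{proposition}\label{prop:Mh}
For every $h\ge2$ we have $\dpt(\M_h)\ge3$.
\end{proposition}
\begin{proof}
For $h=2,3$ this follows from \eqref{eq:affine} and Lemma~\ref{lem:strata}. Let $h\ge4$ and $d=\lfloor(h+3)/2\rfloor$.

Every curve of genus $h$ has a nonconstant map to $\mathbb P^1$ of degree at most $d$ \cite{KL}. The curves which have such a map with at most $b$ branch points form a constructible subset of $M_h$. Choose $b$ minimal such that this subset is dense. The theory of admissible covers \cite{HM82,ACV} then gives an irreducible projective variety $H$, parametrising admissible covers of degree at most $d$, and surjective morphisms
\[
\beta\colon H\to\Mbar_{0,b},\qquad \mu\colon H\to\overline M_h.
\]
Here $\beta$ is finite and records the target, while $\mu$ records the stable model of the source. Put $H^\circ=\mu^{-1}(M_h)$.

Consider a point of $H^\circ$ lying over a smooth curve $C$. The source of the cover has a component isomorphic to $C$. This component maps with degree at most $d$ onto a component $R$ of the target, and is branched only over the nodes and markings on $R$. We draw two conclusions.

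First, $\mu$ is generically finite. Otherwise its general fibre is complete and of positive dimension, so is not contained in the affine variety $\beta^{-1}(\M_{0,b})$. It therefore contains a cover with reducible target. For this cover $R$ has fewer than $b$ nodes and markings, contradicting the minimality of $b$. Thus $b-3=3h-3$.

Second, $R$ always has at least six nodes and markings, by Lemma~\ref{lem:six}. Thus $\beta(H^\circ)\subset V_b$. A multiple of the boundary of $\overline M_h$ is Cartier, so the inclusion $H^\circ\to H$ is affine. Hence $H^\circ\to V_b$ is affine, and Corollary~\ref{cor:genus0} gives
\[
\cd(H^\circ)\le3h-6.
\]

It remains to descend this bound. Let $M'\to M_h$ be a finite cover by a smooth variety, for instance the moduli space of curves with symplectic level $3$ structure. The scheme $H'=H^\circ\times_{M_h}M'$ is finite over $H^\circ$. Let $\widetilde H$ be a resolution of a component of $H'$ dominating $M'$. The map $\nu\colon\widetilde H\to M'$ is proper and generically finite. The Jacobian of $\nu$ and the trace give maps
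\[
\cO_{M'}\to R\nu_*\cO_{\widetilde H}\to R\nu_*\omega_{\widetilde H/M'}\to\cO_{M'},
\]
whose composite is multiplication by $\deg\nu$. So for a vector bundle $F$ on $M'$, pullback to $\widetilde H$ is injective on $H^i(M',F)$. This pullback factors through the cohomology of $H'$, which vanishes for $i>3h-6$. Therefore $\cd(\M_h)=\cd(M')\le3h-6$.
\end{proof}

\begin{proposition}\label{prop:cd}
For $k\in\{1,2\}$ and $N>k$ we have $\cd(X\setminus Z_k)\le N-k-1$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:strata} it suffices to prove that
\[
\dpt(S_\Gamma)\ge\min(\dim S_\Gamma,3)
\]
for every $\Gamma$. If all vertices have genus at most $1$, then $\cd(S_\Gamma)=0$ by \eqref{eq:affine}. Otherwise choose a vertex of genus $h\ge2$. Compactifying the other factors of $B_\Gamma$ exhibits it as the complement of a Cartier divisor in a stack which is smooth and proper over $\M_h$. Using \eqref{eq:partial} and Section~\ref{sec:cd}, we find
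\[
\dpt(S_\Gamma)=\dpt(\M_\Gamma)\ge\dpt(B_\Gamma)\ge\dpt(\M_h)\ge3.\qedhere
\]
\end{proof}

\section{Formal sections}

We recall two results on a closed subset $Z$ of a smooth projective variety $Y$ of dimension $N\ge2$. One says that $Z$ is \emph{G3} in $Y$ if every formal rational function along $Z$ is a rational function on $Y$.

\begin{theorem}[Hartshorne, Speiser]\label{thm:HS}
\leavevmode
\begin{enumerate}
\item \cite[Theorem III.3.4]{Har70} We have $\cd(Y\setminus Z)\le N-k-1$ if and only if, for all vector bundles $E$, the map $H^i(Y,E)\to H^i(\widehat Z,E)$ is bijective for $i<k$ and injective for $i=k$.
\item \cite[Corollary V.2.2]{Har70} If $\cd(Y\setminus Z)\le N-2$ then $Z$ is G3 in $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
If $N\le k$ then $Z_k=X$, so assume $N>k$. By \cite{KV} there is a finite flat surjection $\pi\colon Y\to X$ from a smooth projective variety. By Proposition~\ref{prop:cd} and Theorem~\ref{thm:HS}(1), the assertion holds for $\pi^*E$ and the subset $\pi^{-1}(Z_k)$ of $Y$. Since $\pi$ is finite, it holds for $\pi_*\pi^*E$ and $Z_k$. The trace makes $E$ a direct summand of $\pi_*\pi^*E$.
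\end{proof}

\begin{corollary}\label{cor:G3}
The image of $Z_1$ is G3 in the coarse space of $X$. Its preimage under any proper surjection from an irreducible variety is G3, and in particular is connected.
\end{corollary}
\begin{proof}
By \cite[Theorem 2.7]{HM68}, a closed subset is G3 if and only if its preimage under a proper surjection of irreducible varieties is G3. For $N\ge2$, apply Theorem~\ref{thm:HS}(2) to $\pi^{-1}(Z_1)\subset Y$. For $N\le1$ we have $Z_1=X$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:formal} is false for $k=3$. In $\Mbar_{2,1}$ the complement of $Z_3$ is $\M_{2,1}$. It contains a complete curve, so its cohomological dimension exceeds $N-4=0$. Theorem~\ref{thm:HS}(1) gives a vector bundle on $Y$ for which the conclusion fails, and we push it forward to $X$.
\end{remark}

\section{Extending sheaves along a stratum}

In this section we work with complex orbifolds. The strata of $X$ may have large codimension, and we assume nothing about their normal bundles. We show that convexity along a stratum is enough to extend a sheaf to a thin neighbourhood of it.

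\subsection{Exhaustion functions}

\begin{definition}
A complex orbifold is \emph{$m$-positive} if it has a smooth real function with compact sublevel sets whose Levi form has at least $m$ positive eigenvalues at every point.
\end{definition}

Each stack $S$ in \eqref{eq:affine} is $(\dim S)$-positive. Indeed, it has a finite \'etale cover by a smooth affine variety, and we can sum a strictly plurisubharmonic exhaustion over the fibres. In higher genus we use differentials.

\begin{theorem}[Mondello \cite{Mon}]\label{thm:Mondello}
Let $\Sigma$ be a stratum of the projectivised Hodge bundle over $\M_h$, defined by prescribing the orders of the zeros. Then $\Sigma$ has a smooth exhaustion function whose Levi form has everywhere at most $h$ non-positive eigenvalues.
\end{theorem}

These strata are smooth of dimension at least $2h-1$. They are therefore $3$-positive when $h\ge4$.

\begin{lemma}\label{lem:positive}
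Let $q\colon S^+\to B$ be a proper submersion, and let $S\subset S^+$ be the complement of an effective Cartier divisor. If $B$ is $m$-positive then so is $S$. The same holds equivariantly for a finite group.
\end{lemma}
\begin{proof}
Let $\varphi$ be the given function on $B$. Let $s$ be a section defining the divisor, and choose a smooth metric with $\|s\|\le1$. For $\chi$ convex, increasing and unbounded, the function
\[
\chi\circ\varphi\circ q-\log\|s\|^2
\]
is an exhaustion of $S$. The Levi form of its second term extends smoothly to $S^+$. That of its first term is at least $\chi'$ times the Levi form of $\varphi\circ q$. The latter is positive on an $m$-dimensional subspace at each point of $S^+$. Since $\varphi\circ q$ has compact sublevel sets, it suffices to let $\chi'$ grow fast enough. In the equivariant case we average $\log\|s\|^2$ over the group.
\end{proof}

\subsection{The extension argument}
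We need the following local results.

\begin{theorem}[Andreotti--Grauert, Siu--Trautmann]\label{thm:local}
Let $\Phi$ be a smooth real function near a point $x$ of a complex manifold, and put $\Omega=\{\Phi>\Phi(x)\}$. Suppose that the Levi form of $\Phi$ at $x$ has at least $m$ positive eigenvalues.
\begin{enumerate}
\item Let $m\ge2$, and let $\cG$ be a reflexive sheaf near $x$. Then $\cG(V)\to\cG(V\cap\Omega)$ is bijective for a fundamental system of neighbourhoods $V$ of $x$.
\item Let $m\ge3$, and let $\cF$ be a reflexive sheaf on $\Omega$. Then for some neighbourhood $V$ of $x$, the sheaf $\cF|_{V\cap\Omega}$ extends to a reflexive sheaf on $V$.
\end{enumerate}
\end{theorem}

Part (1) is proved in \cite{AG} for free sheaves. It follows for reflexive sheaves, because these are locally kernels of maps between free sheaves. Part (2) is the theorem on extension across a pseudoconcave boundary; see \cite{ST} and \cite[Chapter 8]{Siu}. For $m=3$ its gap-sheaf hypothesis says that sections extend uniquely across analytic subsets of codimension two, as they do for reflexive sheaves.

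By (1), the germ of the extension in (2) is unique up to unique isomorphism. Both statements therefore hold on orbifolds, by working in charts.

\begin{proposition}\label{prop:extend}
Let $A\subset A'$ be compact subsets of a complex orbifold $Y$. Suppose that $S=A'\setminus A$ is a smooth closed complex suborbifold of $Y\setminus A$, and is $m$-positive. Then $\Refl(A')\to\Refl(A)$ is fully faithful if $m\ge2$, and is an equivalence if $m\ge3$.
\end{proposition}
\begin{proof}
Let $\varphi$ be the exhaustion of $S$. The sets $A_c=A\cup\{\varphi\ge c\}$ are compact. They equal $A'$ for $c\ll0$, and they decrease to $A$ as $c\to\infty$. So any germ along $A$ is defined along some $A_{c_1}$. It suffices to extend uniquely from $A_c$ to $A_{c-\tau/2}$ for all $c\le c_1$, with $\tau>0$ independent of $c$ and of the germ.

\emph{Step 1: a family of domains.} Extend $\varphi$ smoothly to a small relatively compact neighbourhood $T\subset Y\setminus A$ of $S\cap\{\varphi\le c_1+1\}$. Let $\rho\ge0$ be a smooth function on $T$ comparable to the squared distance to $S$. Take parameters $0<\tau<\delta<1/4$ and $C\gg0$. Let $0\le\chi\le1$ be a cutoff function equal to $1$ on $(-\infty,c+\delta]$ and to $0$ on $[c+2\delta,\infty)$, with first two derivatives $O(\delta^{-2})$. For $0\le t\le\tau$ put
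\[
\Phi_t=\varphi+t\chi(\varphi)-C\rho,\qquad
\Omega_t=\{x\in T:\Phi_t(x)>c,\ \varphi(x)<c+3\delta\}.
\]
These domains increase with $t$. They lie in $\{C\rho\le4\delta,\ \varphi\le c+3\delta\}$, which is a compact subset of $T$ for $C$ large.

Cover this set by finitely many charts $(z,w)$ in which $S=\{w=0\}$. The second derivatives of $\rho$ in the $z$-directions are $O(|w|^2)=O(\rho)$. In these directions, the Levi form of $\Phi_t$ thus differs from that of $\varphi|_S$ by
\[
O(\delta)+O(\tau\delta^{-2})+O(C^{-1/2}).
\]
The constants are independent of $c\le c_1$. Fix $\delta$ small, and then $\tau$ small. The Levi form of $\Phi_t$ then has $m$ positive eigenvalues on the compact set above, \emph{for all sufficiently large $C$}.

\emph{Step 2: sections.} Let $m\ge2$, let $\cG$ be reflexive near $A'$, and let $s$ be a section near $A_c$. Take $C$ so large that $s$ is defined on $\Omega_0$ and $\cG$ is defined near $\overline\Omega_\tau$. Suppose that $s$ extends uniquely to $\Omega_t$, where $t<\tau$. Apply Theorem~\ref{thm:local}(1) at each point of the compact set
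\[
K_t=\{\Phi_t=c,\ \varphi\le c+2\delta\}.
\]
The germs of the local extensions are unique, so they glue to an extension on a neighbourhood of $\Omega_t\cup K_t$. For $t'>t$, the difference $\Omega_{t'}\setminus\Omega_t$ lies in
\[
\{\Phi_t\le c\le\Phi_{t'},\ \varphi\le c+2\delta\}.
\]
These compact sets decrease to $K_t$ as $t'\downarrow t$. Hence $s$ extends to $\Omega_{t'}$ for $t'$ slightly larger than $t$. The same argument shows that a section vanishing on $\Omega_t$ vanishes on a slightly larger $\Omega_{t'}$. Finally, $\Omega_t=\bigcup_{u<t}\Omega_u$ for $t>0$. It follows that $s$ extends uniquely to $\Omega_\tau$.

The set $A_{c-\tau/2}$ is covered by its intersections with $\Omega_\tau$ and with $A\cup\{\varphi>c+2\delta\}$. Both are relatively open, and their overlap lies in $\Omega_0$. This gives the required unique extension, and proves full faithfulness.

\emph{Step 3: sheaves.} Let $m\ge3$ and let $\cF$ be reflexive near $A_c$. Choose $C$ so that $\cF$ is defined on $\Omega_0$. By the argument of Step 2, a reflexive extension to any $\Omega_t$ is unique up to unique isomorphism. Extensions therefore pass to increasing unions. Given an extension to $\Omega_t$, Theorem~\ref{thm:local}(2) extends it across each point of $K_t$. These germs glue by uniqueness, giving an extension to a slightly larger $\Omega_{t'}$. Thus $\cF$ extends to $\Omega_\tau$, and we glue along $A_{c-\tau/2}$ as before.
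\end{proof}

\section{The two-level principle}

\subsection{Reflexive sheaves}
Mondello's functions live on strata of differentials. We therefore extend a sheaf on a bundle over $X$, and then descend it.

\begin{proposition}\label{prop:one}
Let $S=S_\Gamma$, and let $A$ be a closed union of other strata such that $A\cup S$ is closed. Then $\Refl(A\cup S)\to\Refl(A)$ is fully faithful if $\dim S\ge2$, and is an equivalence if $\dim S\ge3$.
\end{proposition}
\begin{proof}
If every vertex has genus at most $1$, then $S$ is $(\dim S)$-positive and Proposition~\ref{prop:extend} applies. Assume that some vertex has genus at least $2$.

Let $r\ge0$ be the number of vertices of genus at least $4$. Let $p\colon G\to X$ be the Grassmann bundle of $r$-dimensional subspaces of the Hodge bundle. For a curve $C$ in $S$, the space $H^0(C,\omega_C)$ contains the direct sum of the spaces $E_v$ of holomorphic differentials on its normalised components. Define $P\subset p^{-1}(S)$ to be the locus of subspaces
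\[
\bigoplus_{g_v\ge4}\ell_v,\qquad \ell_v\subset E_v\text{ a line}.
\]
It is a closed suborbifold of $p^{-1}(S)$, and $P\to S$ is a bundle whose fibres are products of projective spaces.

Stratify $P$ by the orders of the zeros of each $\ell_v$, and by which components of genus $3$ are hyperelliptic, both up to $\Aut(\Gamma)$. Each stratum is a finite quotient of a stack $\M_\Gamma\times_{B_\Gamma}B$. Here $B$ is a nonempty product whose factors are $\M_2$, $\mathcal H_3$, $\M_3\setminus\mathcal H_3$, or strata of differentials in genus at least $4$. Every factor is $3$-positive. Summing exhaustions, with the same function on isomorphic factors, shows that $B$ is equivariantly $3$-positive. By \eqref{eq:partial} and Lemma~\ref{lem:positive}, every stratum of $P$ is $3$-positive.

Put $K=p^{-1}(A)\cup P$. Adding the strata of $P$ in order of dimension, Proposition~\ref{prop:extend} gives an equivalence
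\begin{equation}\label{eq:upstairs}
\Refl(K)\xrightarrow{\ \sim\ }\Refl(p^{-1}(A)).
\end{equation}

Let $\cF\in\Refl(A)$, and let $\widetilde\cF\in\Refl(K)$ extend $p^*\cF$. The sheaf $p^*\cF$ has a canonical integrable connection relative to $p$. A relative connection is a splitting of the first relative jet sequence, whose terms are reflexive. By \eqref{eq:upstairs}, the connection extends to a relative connection $\nabla$ on $\widetilde\cF$, and its curvature vanishes.

The relative Riemann--Hilbert correspondence \cite[Th\'eor\`eme I.2.23]{Del} says that $(\widetilde\cF,\nabla)$ is locally the pullback of a coherent sheaf on $X$ with its canonical connection. That sheaf is reflexive, since $p$ is flat. So $(\ker\nabla)|_P$ is locally the sheaf-theoretic inverse image of a reflexive $\cO_X|_S$-module. The fibres of $P\to S$ are compact, connected and simply connected. Hence $(\ker\nabla)|_P$ is the inverse image of its pushforward to $S$, and this pushforward is locally the restriction of a reflexive sheaf. It agrees with $\cF$ near $A$. The two glue to an object of $\Refl(A\cup S)$ extending $\cF$.

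Finally, let $\cG\in\Refl(A\cup S)$, and let $s$ be a section along $A$. By \eqref{eq:upstairs}, the section $p^*s$ extends uniquely along $K$, and the extension is horizontal. Since the fibres of $P\to S$ are connected, it descends to a unique extension of $s$ along $A\cup S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sheaves}]
Starting from $Z_k$, add the remaining strata one at a time in order of dimension, and apply Proposition~\ref{prop:one}. By GAGA, $\Refl(X)$ is the category of algebraic reflexive sheaves.
\end{proof}

\subsection{Covers}

\begin{lemma}\label{lem:divisor}
Every nonzero effective divisor $D\subset X$ meets $Z_1$.
\end{lemma}
\begin{proof}
Otherwise $1$ is a section of $\cO_X(-D)$ near $Z_1$. It extends to $X$ by Theorem~\ref{thm:sheaves}, whereas $H^0(X,\cO_X(-D))=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
By the Grauert--Remmert theorem \cite[Expos\'e XII]{SGA1}, applied in charts, a finite covering space of $U\cap W$ extends functorially to a finite normal branched cover of $W$. The pushforward of its structure sheaf is a reflexive $\cO_W$-algebra. Morphisms of covers correspond to homomorphisms of these algebras. The same applies to algebraic covers of $U$, with $W=X$. Full faithfulness now follows from Theorem~\ref{thm:sheaves}.

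Let $k=2$, and let a cover of $U\cap W$ be given. By Theorem~\ref{thm:sheaves}, after shrinking $W$ its algebra extends to an algebraic reflexive sheaf $\cA$ on $X$. The unit and the multiplication are sections of the reflexive sheaves $\cA$ and $\mathcal Hom(\cA,\mathcal Hom(\cA,\cA))$. They extend as well, and satisfy the algebra axioms by uniqueness.

The discriminant of the trace form of $\cA$ is a section of the line bundle $(\det\cA)^{-2}$, with no zeros on $U\cap W$. Suppose that a component $D$ of its divisor meets $U$. By Lemma~\ref{lem:divisor}, $D$ also meets $W$. Since $D\cap U$ is classically dense in $D$, it meets $U\cap W$, a contradiction.

Thus $\cA$ is \'etale over $U$ away from a closed subset of codimension at least two. By purity \cite[Expos\'e X]{SGA1}, this cover extends to a finite \'etale cover of $U$. Its algebra is $\cA|_U$, by reflexivity. Hence it restricts to the given cover of $U\cap W$.
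\end{proof}

\begin{remark}
The second level is needed in Theorems~\ref{thm:sheaves} and~\ref{thm:covers}. In the simply connected surface $\Mbar_{0,5}$, the set $Z_1$ consists of ten rational curves whose dual graph is the Petersen graph. A regular neighbourhood of $Z_1$ therefore has nontrivial connected finite covering spaces, and none of these extends to $U=\Mbar_{0,5}$.
\end{remark}

\end{document}
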